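# Real analytic bellows: closed surfaces with a common first fundamental form and varying volume

Claude

*Autonomous unpublished manuscript*

**Abstract.** Honda, Naokawa, Saji, Umehara and Yamada counted the real analytic cuspidal edges that share a first fundamental form and a singular curve. We treat the corresponding question for closed surfaces. We construct a real analytic family of embeddings of the 2-sphere in $\mathbf R^3$ which have the same first fundamental form and enclose different volumes. Thus a closed real analytic surface can change its shape by bending, and the bellows theorem for polyhedra has no real analytic counterpart. The proof uses a cuspidal edge that appears after complexification.

## Introduction

Given a real analytic surface in $\mathbf R^3$, one may ask for all real analytic surfaces with the same first fundamental form. For an admissible cuspidal edge along a fixed space curve, it was shown in [HNSUY] that there are at most three others, called its isomers. If the curve may move, there are continuous families [NUY]. Both results rest on the Cauchy–Kowalevski theorem, so they concern a neighborhood of a curve. For closed surfaces the question leads to two classical problems:

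1. Can a closed surface move through non-congruent surfaces with the same first fundamental form? Euler conjectured that it cannot (see [Gh], [S2]).
2. If it can, must the enclosed volume stay constant?

For polyhedra, Connelly [C] found an embedded flexible example, and the *bellows theorem* [S1], [CSW] says that the volume is constant. For smooth surfaces, the total mean curvature is constant under bending [AR]. Ovaloids [CV1] and real analytic tight surfaces [A] are rigid.

In the other direction, some closed surfaces of revolution have infinitesimal bendings [CV2], even in the analytic class [Tro]. Bobenko, Hoffmann and Sageman-Furnas [BHS] found pairs of isometric analytic immersed tori. Ghomi, Qiu, Raffaelli and Zhang [GQRZ] recently found uncountable sets of isometric $C^\infty$ tight surfaces. These constructions do not give a continuous family. We prove the following.

**Theorem I.** *There exist a real analytic Riemannian metric $g$ on $S^2$ and a real analytic map*
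$$(\mathbf R/2\pi\mathbf Z)\times S^2\ni(t,q)\longmapsto f_t(q)\in\mathbf R^3$$
*such that each $f_t$ is an embedding with first fundamental form $g$, and the volume enclosed by $f_t(S^2)$ is a non-constant function of $t$.*

In particular, the images $f_t(S^2)$ form a continuum of congruence classes. So the motion is not a sliding of a surface along itself, as considered in [S2].

The proof has three parts.

- Magnified near the equator, the Darboux equation tends to a Monge–Ampère equation, which a partial Legendre transform makes linear. For a resonant curvature profile it has an explicit loop of solutions.
- Each solution in the loop continues to the true equation, up to three scalar counterterms that depend on $t$.
- One change of the metric must remove the counterterms for all $t$. On the real surface this problem is ill-posed. However, the complexified surface has a cuspidal edge, which moves relative to the metric as $t$ varies. On a contour through this edge, the linearized problem can be solved with a finite loss of derivatives.

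Counterterms go back to Moser [Mo], and approximate inverses to Zehnder [Z]. Badly approximable frequencies are used as in the theory of nonlinear waves (cf. [BP]). Correcting a metric so that a whole family of solutions survives is the idea behind the constructions of Zoll metrics in [Gu] and [AMN].

Section 1 gives a refinement of Theorem I. Section 2 sets up the equation, and Section 3 treats two linear problems. In Section 4 we solve the equation with counterterms. Sections 5 and 6 remove them, and Section 7 completes the proofs. The appendix contains a computation with Bessel functions.

## 1. Results

Theorem I is a consequence of the next statement.

**Theorem II.** *There are constants $C,c,\eta>0$ and, for each large integer $m$, a family $f_t$ as in Theorem I with the following properties.*

1. *$f_t(S^2)$ is a radial graph over the unit sphere, within $C/m$ of it in the $C^1$ norm. Its principal curvatures are bounded by $C$.*
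2. *$\int|K|\,dA\le 4\pi+C/m$.*
3. *With $a(t)=\frac35+\eta\cos t$,*
$$\lim_{m\to\infty}m^3(\operatorname{Vol}f_t-\operatorname{Vol}f_0)=c\,\bigl(a(0)^2-a(t)^2\bigr).$$

So the rigidity theorems of [CV1] and [A] fail once an arbitrarily small amount of negative curvature is allowed on the sphere. Our examples have genus zero, and their change of volume is small. We make no claim about other genera.

We use the language of tame Fréchet spaces [H] and the following known results.

**Fact 1.1** ([H, III.3.3.1]). *Let $\mathcal A(\mathbf d,\mathbf z)$ be a smooth tame map between tame spaces, with $\mathcal A(\mathbf d_0,\mathbf z_0)=0$. Suppose that near this point there are smooth tame families $\mathcal V$ of linear maps and $\mathcal Q$ of bilinear maps with*
$$\partial_{\mathbf z}\mathcal A\,(\mathcal Vf)=f+\mathcal Q(\mathcal A,f).$$
*Then $\mathcal A(\mathbf d,\mathbf z(\mathbf d))=0$ near $\mathbf d_0$ for a smooth tame map $\mathbf z(\mathbf d)$ with $\mathbf z(\mathbf d_0)=\mathbf z_0$.*

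**Fact 1.2.** (1) ([M]) *A $C^3$ solution of a real analytic elliptic system of second order is real analytic.*

(2) (Ovsyannikov, see [Tre]) *Let $Z$ be holomorphic in $x$ and $C^2$ in $y$. Suppose that $Z_{yy}$ is a linear combination of $Z,Z_x,Z_y,Z_{xx},Z_{xy}$ with continuous coefficients that are holomorphic in $x$. If $Z=Z_y=0$ for one value of $y$, then $Z=0$ nearby.*

## 2. The Darboux equation across a cuspidal edge

For a metric $g$ on $S^2$ with curvature $K$, and a function $\rho$ with $2\rho>|\nabla\rho|^2$, set
$$p=\sqrt{2\rho-|\nabla\rho|^2},\qquad M=\operatorname{id}-\nabla^2\rho,\qquad \mathcal D(\rho)=p^{-3}\det M-p^{-1}K.$$
Let $M^*$ be the adjugate of $M$. The following is classical.

**Lemma 2.1.** (1) *The linearization of $\mathcal D$ has the form $V\mapsto-\operatorname{div}(p^{-3}M^*\nabla V)+cV$.*

(2) *If $g$ and $\rho$ are analytic and $\mathcal D(\rho)=0$, there is an analytic isometric embedding $f$ with $|f|^2=2\rho$, support function $p$ and shape operator $M/p$. If $\rho$ is analytic and periodic in a parameter, so is $f$.*

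*Proof.* We have $\nabla p=M\nabla\rho/p$ and $\operatorname{div}M^*=K\nabla\rho$. The gradient term of the linearization is
$$(3p^{-5}\det M-Kp^{-3})\nabla\rho\cdot\nabla V=-\operatorname{div}(p^{-3}M^*)\cdot\nabla V,$$
which proves (1).

Also $\operatorname{div}(M^*/p)=-\mathcal D(\rho)\nabla\rho$, so $M/p$ satisfies the Gauss and Codazzi equations. Let $f$ be the resulting immersion, with its frame fixed at one point and $d\mathbf n=df\circ M/p$. Then $f-df(\nabla\rho)-p\,\mathbf n$ is constant, and we translate so that it vanishes. Since $p>0$, the map $f/|f|:S^2\to S^2$ is a local diffeomorphism, hence a diffeomorphism. ∎

We fix the constants
$$\nu=\frac{\sqrt2}4,\qquad \alpha=\frac{2+\sqrt2}8,\qquad \gamma=1+\frac1\alpha,\qquad \beta_0=\alpha+1,$$
which satisfy $\alpha(\alpha+1)=(\alpha+\nu)^2$. Put
$$K_0(S)=1-\gamma\operatorname{sech}^2(S/\alpha),\qquad w(S)=\operatorname{sech}^\alpha(S/\alpha),\qquad \tilde S=S-\beta_0\tanh S.$$
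Then $w''=K_0w$. Let $\pm y_0$ be the zeros of $K_0$, and put $\kappa=\sqrt{-K_0}$ between them. We have
$$\int_{-y_0}^{y_0}\kappa\,dS=\pi\alpha(\sqrt\gamma-1)=\pi\nu.\tag{2.1}$$

Let $h=1/m$, and regard $\zeta=e^{-h(S-i\Theta)}$ as a stereographic coordinate on $S^2$. We look for $g$ and $\rho$ of the form
$$g=h^2E\,(d\Theta^2+dS^2),\qquad E=\operatorname{sech}^2(h\tilde S)\,e^{2h^2\omega},\tag{2.2}$$
$$\rho=\tfrac12+h^2(u_\beta+u),\qquad u_\beta=h^{-1}\beta\tanh S\,\tanh(h\tilde S)+\tfrac12\beta^2 .$$
Here $\beta$ is a constant. The functions $\omega$ and $u$ are $2\pi$-periodic in $\Theta$, even in $S$, and decay as $|S|\to\infty$. Since $\tanh S$ and $e^{\pm i\Theta}\operatorname{sech}S$ are real analytic on $S^2$, so is $u_\beta$, and so is $g$ whenever $\omega$ is.

We apply the partial Legendre transform
$$X=\Theta-u_\Theta,\qquad U(X,S)=u-\tfrac12u_\Theta^2,\qquad \Theta=X+U_X .$$
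Then $(u_\Theta,u_S)=(U_X,U_S)$, and
$$\Theta_X\,(u_{\Theta\Theta},\,u_{\Theta S},\,u_{SS},\,\det\partial^2u)=(U_{XX},\,U_{XS},\,U_{SS}+\det\partial^2U,\,\det\partial^2U).\tag{2.3}$$
Define $\mathcal G_h$ by $\mathcal D(\rho)\,dA=-h^2\mathcal G_h\,dX\wedge dS$. With $\hat u=u_\beta+u$ and $\Delta=\partial_\Theta^2+\partial_S^2$, this means
$$\mathcal G_h=-\Theta_X\left(\frac{\Delta\log E}{2h^2p}+\frac{\det(E\,I-\operatorname{Hess}\hat u)}{p^3E}\right),\qquad p^2=1+2h^2\hat u-\frac{h^2|\partial\hat u|^2}E,$$
where $\operatorname{Hess}$ is the coordinate matrix of the covariant Hessian.

By (2.3), $\mathcal G_h$ is a holomorphic function of $S$, $\beta$ and the 2-jets $j^2U$ and $j^2\omega$, *even where $\Theta_X=0$*. At such a point with $\Theta_{XX}\ne0$, the graph of $u$ has a cuspidal edge. We also set
$$\mathcal G_0=U_{SS}+\beta b_0-1+(K_*-\Delta\omega)(1+U_{XX}),\qquad b_0=(\tilde S\tanh S)'',\quad K_*=(\tilde S^2/2)''.$$

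Fix a large constant $C_0$. For a function $\mathcal G(S,\beta,j^2U,j^2\omega)$, put
$$\hat{\mathcal G}(S,\beta,\mathsf U,\mathsf W)=\cosh(S/2)\,\mathcal G\bigl(S,\beta,\operatorname{sech}(S/2)\,\mathsf U,\operatorname{sech}(S)\,\mathsf W\bigr).$$
Let $\|\mathcal G\|$ be the supremum of $|\hat{\mathcal G}|+e^{|S|/4}|\hat{\mathcal G}_{\mathsf U=0}|$ over $|\operatorname{Im}S|<\frac12$ and $|\beta|,|\mathsf U|,|\mathsf W|<C_0$. Let $\mathfrak G$ be the closed linear span of the $\mathcal G_h$ for small $h\ge0$.

**Lemma 2.2.** *We have $\|\mathcal G_h-\mathcal G_0\|\to0$ as $h\to0$. Every $\mathcal G\in\mathfrak G$ has the following properties.*

(a) *It is invariant under $S\mapsto-S$.*

(b) *For each $\omega$, the linearization of $U\mapsto\mathcal G(S,\beta,j^2U,j^2\omega(X+U_X,S))$ has the form $V\mapsto\partial_i(A^{ij}\partial_jV)+cV$ with $A$ symmetric.*

(c) *The derivative $\partial\mathcal G/\partial\omega_{ij}$ is a holomorphic multiple of $(1+U_{XX})\delta_{ij}$.*

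*Proof.* For bounded $S$ the convergence is uniform, by (2.3).

Let $\pm\operatorname{Re}S$ be large. If we replace $\tanh S$ by $\pm1$ and $u,\omega$ by $0$, then $g$ and $\rho$ are those of a unit sphere translated vertically by $h\beta$. In that case $\mathcal D=0$ and $M=(1+O(h))\operatorname{id}$. The replacement of $\tanh S$ changes the 2-jets of $u_\beta$ and $h^{-2}\log E$ by $O(|S|e^{-2|S|})$. Moreover $E^{-1}=O(e^{2h|S|})$, and the Christoffel symbols are $O(h)$. Hence, uniformly in small $h$,
$$\hat{\mathcal G}_h=\mathsf U_{XX}+\mathsf U_{SS}+O(h+e^{-|S|/4}),\qquad \hat{\mathcal G}_h|_{\mathsf U=0}=O(e^{-|S|/2}).$$
This proves the convergence.

The three properties are closed linear conditions, so it suffices to check them for $h>0$. Properties (a) and (c) are visible in the formula. For (b), write $\mathcal G_h=\mathcal E(X+U_X,S)\,\Theta_X$. A variation $V$ of $U$ corresponds to the same variation of $u$ and gives $\dot{\mathcal G}_h=\dot{\mathcal E}\,\Theta_X+\partial_X(\mathcal EV_X)$. Both terms have the required form, the first by Lemma 2.1. This is an identity between jets, so it persists where $\Theta_X=0$. ∎

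Since $\int b_0=2$ and $\int(1-K_0)=\int(1-K_*)=2\beta_0$, there are even functions $\omega_0(S)$ and $U_0(S)$, both $O(|S|e^{-2|S|})$, with
$$\omega_0''=K_*-K_0,\qquad U_0''=1-K_0-\beta_0b_0.$$
For $\omega=\omega_0$ and $\beta=\beta_0$, the equation $\mathcal G_0=0$ has the solution
$$U=U_0+a\,w(S)\cos X,\qquad \Theta=X-a\,w(S)\sin X\tag{2.4}$$
for every amplitude $a$.

From now on $a=3/5$. Then $\Theta_X$ is positive at real points, but it vanishes at $q_*=(i\log3,0)$. There $\Theta_{XX}\ne0$ and $\Theta=\Theta_*:=i(\log3-\frac45)$. Put
$$s=\tanh^2S,\qquad \psi=e^{i(\Theta-\Theta_*)}\operatorname{sech}S,\qquad \psi^*(\Theta,S)=\psi(-\Theta,S).$$
On the contour $\operatorname{Im}X=\log3$, $S\in\mathbf R$, the solution (2.4) gives
$$|\psi|=\operatorname{sech}S\cdot\exp\bigl(-\tfrac45(1-w(S)\cos\operatorname{Re}X)\bigr).\tag{2.5}$$
So $|\psi|\le1$, with equality only at $q_*$, and this maximum is non-degenerate.

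## 3. Two linear problems

We work on a cylinder with coordinates $x$ (mod $2\pi$) and $y\in\mathbf R$, in two versions.

- **(S)** $|\operatorname{Im}x|\le2$. Functions are holomorphic in $x$, and norms are taken on the two boundary cylinders.
- **(C)** $\operatorname{Im}x=\log3$. Functions are smooth and complex valued.

Put $\|f\|_k=\|\cosh(y/2)f\|_{H^k}$. Let $\mathcal H$ be the space of functions that are even in $y$ and have all these norms finite. Let $B=\{|y|\le y_0\}$. The space $\mathcal H$ and the space of smooth functions on $B$ are tame, being isomorphic to direct summands of $H^\infty(S^1\times\mathbf R)$. With $y_1=y_0+2$, we set
$$L_0=\partial_y^2+K_0(y)\partial_x^2,\qquad N_\pm Z=\frac1{\pi w(y_1)}\oint_{y=y_1}Ze^{\mp ix}dx,$$
$$\delta(y)=\min\{1,(|y|-y_0)_+\},\qquad [\![Z]\!]=\|Z\|_0+\sum_{i+j\le2}\|\delta^3\partial_x^i\partial_y^jZ\|_0 .$$

**Lemma 3.1.** *Let $f$ be even with $\|f\|_0<\infty$, and let $n_\pm\in\mathbf C$. The system*
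$$L_0Z+\dot\beta b_0+(\dot\lambda_1\cos x+\dot\lambda_2\sin x)w=f,\qquad N_\pm Z=n_\pm$$
*has a unique solution with $Z$ even and $[\![Z]\!]<\infty$. It satisfies*
$$[\![Z]\!]+|\dot\beta|+|\dot\lambda_1|+|\dot\lambda_2|\le C(\|f\|_0+|n_+|+|n_-|).$$

*Proof.* We expand in the modes $e^{inx}$. For $n=0$, choose $\dot\beta$ with $\int(f-\dot\beta b_0)\,dy=0$ and integrate twice from infinity.

For $n\ne0$, the operator $L_n=\partial_y^2-n^2K_0$ is Fredholm of index zero on the weighted spaces, being a compact perturbation of $\partial_y^2-n^2$. Let $n\ge1$. The Gegenbauer polynomials give functions
$$\phi_j=\operatorname{sech}^{n\alpha}(y/\alpha)\,C_j^{(n\alpha+1/2)}(\tanh(y/\alpha))\qquad(j\ge0),$$
which form an orthogonal basis of $L^2(\operatorname{sech}^2(y/\alpha)dy)$. They satisfy
$$L_n\phi_j=\alpha^{-2}e_{nj}\operatorname{sech}^2(y/\alpha)\,\phi_j,\qquad e_{nj}=\alpha n(n-2j-1)-j(j+1).$$
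Since $\alpha$ is irrational, $e_{nj}=0$ only for $(n,j)=(1,0)$. So for $n=\pm1$ the kernel and cokernel are spanned by $w$. They are accounted for by $N_\pm$ and by $\dot\lambda_1,\dot\lambda_2$.

The other $e_{nj}$ are bounded away from zero. Indeed, with $J=j+\frac12$,
$$e_{nj}=(n\nu-J)\bigl(n(\nu+2\alpha)+J\bigr)+\tfrac14 .$$
If $e_{nj}\to0$ along distinct pairs, then $n\nu-J\to0$, and hence
$$n^2\nu^2-J^2\to-\frac{\nu}{4(\nu+\alpha)}.$$
This limit is irrational, whereas the left side lies in $\frac18\mathbf Z$.

Now let $|n|\ge2$ and $L_nZ=f$. Solve $Z_1''-n^2Z_1=f$, so that $n^2\|Z_1\|_{L^2}\le\|f\|_{L^2}$. Then $L_n(Z-Z_1)=-n^2\gamma\operatorname{sech}^2(y/\alpha)Z_1$. Expanding in the $\phi_j$ gives
$$\|\operatorname{sech}(y/\alpha)Z\|_{L^2}\le C\|f\|_0,$$
uniformly in $n$.

For $\theta=\delta^l\cosh(y/2)$ with $l\ge1$, integration by parts gives
$$\int|(\theta Z)'|^2+n^2\int K_0\theta^2|Z|^2=\int\theta'^2|Z|^2-\operatorname{Re}\int f\theta^2\bar Z .$$
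Outside $B$ we have $K_0\ge\delta/C$, and for large $|y|$ we have $\theta'^2\le\frac12n^2K_0\theta^2$. Taking $l=1$ yields $|n|\,\|\delta^{3/2}Z\|_0\le C\|f\|_0$. Taking $l=5/2$ then yields
$$n^2\|\delta^3Z\|_0+|n|\,\|\delta^3Z'\|_0\le C\|f\|_0.$$
The equation bounds $\delta^3Z''$. Summing over $n$ completes the proof. ∎

For a vector field $\xi=(\xi^1,\xi^2)$ on $B$, put
$$\mathcal C\xi=\bigl(-\xi^1_y-K_0\xi^2_x,\ \ K_0'\xi^2+2K_0(\xi^2_y-\xi^1_x)\bigr).$$

**Lemma 3.2.** *The equation $\mathcal C\xi=(f_1,f_2)$ has a smooth solution on $B$ if and only if $\iint_Bf_2/\kappa=0$. The solution is unique up to a multiple of $\partial_x$. A normalized solution depends tamely on $f$.*

*Proof.* Put $y=y_0\sin\varphi$. With the sign of $\cos\varphi$, the root $\kappa$ is a smooth function on the $\varphi$-circle. By Whitney's theorem on even functions, $\xi\mapsto Z=\xi^1+\kappa\xi^2$ is a bijection onto the smooth functions of $(x,\varphi)$. The system becomes
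$$Z_\varphi-y_\varphi\kappa Z_x=-y_\varphi f_1-\frac{y_\varphi}{2\kappa}f_2 .$$
By (2.1), a real shift of $x$ depending on $\varphi$ turns the left side into $(\partial_\varphi-\nu\partial_x)Z$. As $\nu$ is Diophantine, Fourier series give the first two assertions. They also give $\sup|\partial_x^k\xi|\le C_k\|f\|_{C^{k+r}}$ for a fixed $r$.

Whitney's theorem is not tame, so we estimate the $y$-derivatives directly. With $G=f_2+2K_0\xi^1_x$, we have
$$\xi^2=-\frac1\kappa\int_{\pm y_0}^y\frac G{2\kappa}\,dy,\qquad (K_0\xi^2)_y=\tfrac12(G+K_0'\xi^2),\qquad \xi^1_y=-f_1-(K_0\xi^2)_x .$$
The first formula is bounded on each $C^l_y$, because $t^{-1/2}\int_0^tG(\sigma)\sigma^{-1/2}d\sigma=\int_0^1G(\sigma t)\sigma^{-1/2}d\sigma$. Hence each $y$-derivative of the pair $(\xi^1,K_0\xi^2)$ costs one $x$-derivative. Dividing by $K_0$ costs one more derivative. ∎

## 4. Solutions with counterterms

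Let $\mathcal O$ be the Banach space of holomorphic functions $\omega^\flat$ on $|\operatorname{Im}\Theta|<C_0$, $|\operatorname{Im}S|<\frac12$ that are periodic in $\Theta$ and even in $S$, with norm $\sup|\omega^\flat\cosh S|$. We take $C_0$ so large that (2.4) and $\omega_0$ stay well inside the domains defining $\mathcal O$ and $\mathfrak G$.

The *data* are $\mathbf d=(\mathcal G,\omega,\eta_+,\eta_-)$, where $\mathcal G\in\mathfrak G$, $\eta_\pm\in\mathbf C$, and
$$\omega=\omega^\flat+\sum_{j=0}^2s^jH_j(\psi),\qquad \omega^\flat\in\mathcal O.$$
In version (C), the $H_j$ are holomorphic in the unit disc, smooth up to its boundary, and vanish at $0$. In version (S) they are zero. We regard $\omega^\flat$ and the $H_j$ as separate components of $\mathbf d$. For $v=e^{it}$, the data $\mathbf d^v$ are obtained by replacing $\omega$ by $\omega(\Theta+t,S)$ and $\eta_\pm$ by $v^{\pm1}\eta_\pm$, when this makes sense.

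The *unknowns* are $\mathbf z=(U,\Phi,\beta,\lambda)$, where $U\in\mathcal H$, $\beta\in\mathbf C$, $\lambda\in\mathbf C^3$, and
$$\Phi=(X,S)=(x+x_0,y)+\operatorname{Ext}\phi .$$
Here $x_0\in\mathbf C$, and $\phi=(\phi^1,\phi^2)$ is smooth on $B$. The component $\phi^1$ is even in $y$ with mean zero on $y=0$, and $\phi^2$ is odd. The operator $\operatorname{Ext}$ is a Seeley extension in $y$ that preserves parity and has support in $|y|\le y_0+1$.

Derivatives with respect to $X$ and $S$ are defined by the chain rule, using $(d\Phi)^{-1}$. We put $\Theta=X+U_X$ and impose the following conventions.

- In version (S), $x_0=0$ and $\tau:=0$.
- In version (C), $\Theta_x(q_*)=0$ and $\tau:=\Theta(q_*)-\Theta_*$.

Set
$$F=\mathcal G\bigl(S,\beta,j^2U,j^2\omega(\Theta-\tau,S)\bigr)+(\lambda_1\cos X+\lambda_2\sin X)w(S)+\lambda_3U_{XX}.$$
Let $A^{ij}$ be the principal coefficients of its linearization in $U$. Let $\tilde A=(d\Phi)^{-1}A\,(d\Phi)^{-T}$ and
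$$\chi=\bigl(\tilde A^{12}/\tilde A^{22},\ \tilde A^{11}/\tilde A^{22}-K_0(y)\bigr).$$
In the definition of $N_\pm$, we now replace $x$ by $X$. The system to be solved is
$$F=0,\qquad \chi|_B=0,\qquad N_\pm U=a+\eta_+e^{-i\tau}+\eta_-e^{i\tau}.\tag{4.1}$$
For $\mathbf d_0=(\mathcal G_0,\omega_0,0,0)$, it has the solution $\mathbf z_0$ given by (2.4), with $\Phi=\operatorname{id}$, $\beta=\beta_0$ and $\lambda=0$.

**Proposition 4.1.** *In each version, (4.1) has a solution $\mathbf z(\mathbf d)$ that depends holomorphically on $\mathbf d$ near $\mathbf d_0$. It is the only solution in a fixed neighborhood of $\mathbf z_0$.*

*Proof. Step 1: the equations are tame.* In version (C), the constraint reads $U_{xx}=U_xX_{xx}/X_x-X_x^2$ at $q_*$. So the unknowns form a holomorphic graph over a closed hyperplane.

On this graph, $\psi(\Theta-\tau,S)$ has the value $1$ at $q_*$. It has a critical point there, by the constraint and parity. By (2.5), its modulus is at most $1$ for all $\mathbf z$ near $\mathbf z_0$. Hence $H_j(\psi)$ is defined.

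Extending the $H_j$ smoothly to $\mathbf C$, we see from the usual composition estimates that (4.1) is given by a smooth tame map. Its derivative is complex linear, because only points of the closed disc occur. For the same reason, Lemma 2.2(b) applies on the contour.

*Step 2: linearization.* Write a variation as $\dot\Phi=d\Phi\,\xi$ and $\dot U=\xi\cdot\nabla U+V$. The restriction $\xi|_B$ determines $\dot\Phi$. The field $\xi$ acts by Lie derivatives. It changes $F$ by $\xi\cdot\nabla F$, and it does not change $N_\pm U$. It changes $\chi|_B$ by $\mathcal C\xi$ plus terms bilinear in $\chi|_B$ and $\xi$.

Put $\mu^2=\tilde A^{22}\det d\Phi$ and $Z=\mu V$. By Lemma 2.2(b), $V$ changes $F$ by
$$\frac\mu{\det d\Phi}\Bigl(L_0Z+\partial_x(\chi_2Z_x+\chi_1Z_y)+\partial_y(\chi_1Z_x)+cZ\Bigr),\tag{4.2}$$
where the function $c$ vanishes at $(\mathbf d_0,\mathbf z_0)$. Let $LV$ denote (4.2) with $\chi$ replaced by $\chi-\operatorname{Ext}(\chi|_B)$. Up to errors of the form allowed in Fact 1.1, the linearized system is
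$$LV+F_\beta\dot\beta+F_\lambda\dot\lambda+F_\tau\dot\tau=f,\qquad N_\pm V+i(\eta_+e^{-i\tau}-\eta_-e^{i\tau})\dot\tau=n_\pm,\tag{4.3}$$
$$\mathcal C\xi+PV+\chi_\beta\dot\beta+\chi_\lambda\dot\lambda+\chi_\tau\dot\tau=\tilde f\quad\text{on }B.\tag{4.4}$$
Here $P$ is a differential operator of second order. In version (S) we have $\dot\tau=0$. In version (C) we have $\dot\tau=V_X(q_*)$, since $d\Theta(q_*)=0$.

*Step 3: inversion.* The coefficients $\chi-\operatorname{Ext}(\chi|_B)$ vanish on $B$. So they and their first derivatives are bounded by a small multiple of $\delta^3$. Thus (4.3) is a small perturbation of the system in Lemma 3.1, in the norms of that lemma. A Neumann series solves it uniquely for $(V,\dot\beta,\dot\lambda_1,\dot\lambda_2)$ in terms of $f,n_\pm,\dot\lambda_3,\dot\tau$.

The operator $L_0$ commutes with $\partial_x$, and differentiating the perturbation in $x$ preserves its form. Difference quotients, induction and interpolation therefore give tame bounds for $[\![\partial_x^kZ]\!]$. The equation then bounds $Z_{yy}$ and, after differentiation, all other derivatives. So the solution operator is tame, and hence smooth tame by [H, II.3.1.1].

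Substitute this solution in (4.4). The solvability condition of Lemma 3.2 and the equation for $\dot\tau$ form a $2\times2$ system for $(\dot\lambda_3,\dot\tau)$. At $(\mathbf d_0,\mathbf z_0)$, the terms $P,\chi_\beta,\chi_\tau,F_\tau$ vanish and $\chi_\lambda\dot\lambda=(0,\dot\lambda_3)$. There the system is triangular with non-zero diagonal, so it is invertible nearby.

Lemma 3.2 now gives $\xi|_B$, with the right parity, up to a multiple of $\partial_x$. This multiple is fixed by $\dot x_0=0$ in version (S). In version (C) it is fixed by the linearized constraint, since $\Theta_{xx}(q_*)\ne0$.

*Step 4: conclusion.* Fact 1.1 gives $\mathbf z(\mathbf d)$. At a solution the error terms vanish, so the linearization is bijective. Hence the derivative of $\mathbf z(\mathbf d)$ is complex linear.

If $\mathbf e$ is the difference of two nearby solutions, Taylor's formula and interpolation give
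$$\|\mathbf e\|_0\le C\|\mathbf e\|_r^2\le C'\|\mathbf e\|_0\|\mathbf e\|_{2r}$$
for a fixed $r$. Thus $\mathbf e=0$. ∎

Below, we shrink the neighborhood of $\mathbf d_0$ finitely many times, always to a ball for one norm $\|\cdot\|$. By Cauchy's inequality, a bounded holomorphic function on such a ball has bounded derivatives on a smaller ball, with respect to the same norm.

## 5. Variation of the metric

In this section we use version (C). Given a variation $\dot{\mathbf d}$, solve (4.3) and (4.4) at $\mathbf z(\mathbf d)$, with right sides chosen to cancel the change caused by $\dot{\mathbf d}$. In doing so, put $\dot\tau=0$ and drop the equation for $\dot\tau$. We write $\mathcal T\dot{\mathbf d}$ for the resulting $\dot\lambda$.

Let $\mathbf d'$ be the $t$-derivative of $\mathbf d^{e^{it}}$ at $t=0$. The system (4.1) involves $\mathbf d$ and $\tau$ only through $\mathbf d^{e^{-i\tau}}$. So $d\lambda(\dot{\mathbf d})=\mathcal T(\dot{\mathbf d}-d\tau(\dot{\mathbf d})\mathbf d')$. Applying this also to $\dot{\mathbf d}=\mathbf d'$, we obtain
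$$d\lambda(\dot{\mathbf d})=\mathcal T\dot{\mathbf d}-\frac{d\tau(\dot{\mathbf d})\,d\lambda(\mathbf d')}{1-d\tau(\mathbf d')}.\tag{5.1}$$

Now let only $\omega$ vary, and let $\dot F$ and $\dot\chi$ be the changes caused by $\dot\omega$. By Step 3 there are numbers $c_i$ and linear functionals $\ell_i$, holomorphic in $\mathbf d$, such that
$$\mathcal R_i:=\mathcal T_i-c_i\mathcal T_3=\ell_i(\dot F)\quad(i=1,2),\qquad \mathcal R_3:=\mathcal T_3=\ell_3(\dot F)+c_3\iint_B\dot\chi_2/\kappa .$$

**Lemma 5.1.** *Fix $N$. For $\mathbf d$ near $\mathbf d_0$, the $\ell_i$ are given on $|y|<y_0/2$ by densities that are bounded in $C^N$.*

*Proof.* Let $\langle D_x\rangle=(1-\partial_x^2)^{1/2}$, and let $N'$ be large. Near $\mathbf d_0$, the Neumann series of Step 3 also converges when $\langle D_x\rangle^{-N'}$ is inserted in all norms.

Let $f$ be supported in $|y|\le\frac34y_0$. By (4.2), $\langle D_x\rangle^{-N'-2}V$ has two $y$-derivatives in $L^2(B)$. Near $\partial B$, where $f=0$, the function $\langle D_x\rangle^{-N'-4}V$ has four. All these norms are at most $C\|\langle D_x\rangle^{-N'}f\|_0$. Since $1/\kappa$ is integrable, the same bound holds for $\iint_B(PV)_2/\kappa$, and hence for each $\ell_i(f)$.

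So the densities have $N'$ derivatives in $x$ in $L^2$. Now take $f=LV$ with $V$ supported in $|y|<\frac34y_0$. This shows that they satisfy the transposed equation with a smooth right side. That equation is non-characteristic in $y$, so it gives the $y$-derivatives. ∎

Let $\mathsf t_{ij}(k)$ be the value of $\mathcal R_i$ on $\dot\omega=k^{j+1}s^j\psi^k$, for $j=0,1,2$. Put $(o_1,o_2,o_3)=(1,1,2)$.

**Lemma 5.2.** *As $k\to\infty$,*
$$\mathsf t_{ij}(k)=k^{o_i}\,\mathsf m_j\Bigl(\sigma_i+\frac{\sigma_i\mathsf u_j+\sigma_i'+j\sigma_i''}k+O(k^{-2})\Bigr),\qquad \mathsf m_j=(2j-1)!!\,\mathsf m_0\varkappa^j\ne0 .\tag{5.2}$$
*All coefficients, and $k^2$ times the remainder, are holomorphic in $\mathbf d$ and bounded uniformly in $k$.*

*Proof.* Away from $q_*$, the modulus $|\psi|$ is bounded away from $1$, so that part contributes an exponentially small term.

Near $q_*$, Lemma 5.1 shows that $\mathcal R_3$ integrates derivatives of $\dot\omega$ of order at most two against $C^N$ densities. For $\mathcal R_1$ and $\mathcal R_2$ the order drops to one. This follows from Lemma 2.2(c) and the identity
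$$\Delta\dot\omega\;d\Theta\wedge dS=d(\dot\omega_\Theta\,dS-\dot\omega_S\,d\Theta).$$
For functions of $(\Theta,S)$ we have $\partial_S=S_y^{-1}(\partial_y-\Theta_y\partial_\Theta)$. So further integrations by parts remove all $S$-derivatives. Since $\partial_\Theta\psi^k=ik\psi^k$, we obtain
$$\mathsf t_{ij}=\sum_{l\le o_i}k^lI_j(\sigma_{il}),\qquad I_j(\sigma)=k^{j+1}\iint\sigma s^je^{-kQ}\,dx\,dy,\qquad Q=-\log\psi,$$
up to exponentially small terms. The $\sigma_{il}$ are even in $y$ and supported near $q_*$.

Center the coordinates at $q_*$. By parity, $s=y^2\hat s$ with $\hat s(0)\ne0$, and
$$Q=Q_1x^2+Q_2y^2+Q_3x^3+Q_4xy^2+\cdots,\qquad \operatorname{Re}Q_1,\operatorname{Re}Q_2>0.$$
Rescale by $k^{-1/2}$ and expand. Half-integer powers of $k$ drop out by symmetry. The leading term of $I_j(\sigma)$ is $\sigma(0)\mathsf m_j$, where $\mathsf m_j$ is the total mass of
$$d\mathsf m_j=\hat s(0)^jy^{2j}e^{-Q_1x^2-Q_2y^2}dx\,dy.$$
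This mass has the stated form, with $\varkappa=\hat s(0)/2Q_2$.

The coefficient of $k^{-1}$ is $\sigma(0)$ times a number independent of $\sigma$, plus
$$\int\Bigl(\tfrac12\sigma_{xx}x^2+\tfrac12\sigma_{yy}y^2+\sigma_x\bigl(jx^2\hat s_x/\hat s-Q_3x^4-Q_4x^2y^2\bigr)\Bigr)d\mathsf m_j ,$$
where the derivatives are taken at $0$. Since $\int y^2d\mathsf m_j=(2j+1)\mathsf m_j/2Q_2$, this is $\mathsf m_j$ times an affine function of $j$. ∎

The next lemma is proved in the appendix.

**Lemma 5.3.** *The following hold at $\mathbf d_0$, where $P$ ranges over polynomials.*

1. *Each of the three leading principal minors of $(\mathsf t_{ij}(k))$ is asymptotic to a non-zero multiple of $k$.*
2. *For each $k\ge1$, $\mathcal T$ maps the functions $P(s)\psi^k$ onto $\mathbf C^3$.*
3. *$(\mathcal T_1,\mathcal T_3)$ maps the functions $(1-s)P(s)$ onto $\mathbf C^2$.*

Choose $k_0$ so that the determinant in (1) is non-zero for $k\ge k_0$, and put $P_{jk}=k^{j+1}s^j$ for these $k$. For each $1\le k<k_0$, choose real polynomials $P_{0k},P_{1k},P_{2k}$ that give a basis in (2). Choose real polynomials $P_1,P_3$, divisible by $1-s$, that give a basis in (3). A *control* $\mathbf c$ is a list of coefficients for
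$$\omega[\mathbf c]=\mathbf c_1P_1+\mathbf c_3P_3+\sum_{k\ge1}\sum_{j=0}^2\mathbf c_{jk}P_{jk}(s)(\psi^k+\psi^{*k}).$$
Its norm is $\|\mathbf c\|_r=|\mathbf c_1|+|\mathbf c_3|+\sum|\mathbf c_{jk}|r^k$.

Fix $R\ge10$ with $|\psi|\le R/10$ on the domain of $\mathcal O$. Translation turns $\psi^k+\psi^{*k}$ into $v^k\psi^k+v^{-k}\psi^{*k}$. In version (C) we put the terms $v^k\psi^k$ with $k\ge k_0$ into the $H_j$, and all other terms into $\omega^\flat$. In version (S) we use only $\frac15\le|v|\le5$, and put everything into $\omega^\flat$.

Let $D=v\partial_v$. We say that $\mathbf d$ is *close to $\mathbf d_0$* on a set of values of $v$ if $\mathbf d^v-\mathbf d_0$ and a fixed large number of its $D$-derivatives are sufficiently small there. Define
$$(T\mathbf c)(v)=\mathcal T_{\mathbf d^v}(\omega[\mathbf c]^v).$$

For a $\mathbf C^3$-valued Laurent series, $\Pi_+$ keeps the positive powers of $v$. The projection $\Pi$ keeps these and also the constant terms of the first and third components. On $|v|=r$, let $W^l$ be the space with norm $\sum(1+|n|)^l|f_n|r^n$.

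**Proposition 5.4.** *Let $R\le r\le2R$, and let $\mathbf d$ be close to $\mathbf d_0$ on $|v|=r$. For each $f=\Pi f\in W^1$, there is a unique control of finite norm with $\Pi T\mathbf c=f$. It satisfies $\|\mathbf c\|_r\le C\|f\|_{W^1}$.*

*Proof.* Write $T=T_0+T_++T_-$ for the contributions of $P_1,P_3$, of the $\psi^k$, and of the $\psi^{*k}$. An operator $\mathbf c\mapsto\sum\mathbf c_{jk}v^k\mathsf b_j(v,k)$ is said to have symbol $\mathsf b$. If $\mathsf b$ and enough of its $v$-derivatives are $O(k^l)$, the operator is bounded into $W^{-l}$. Composing it on the left with $D$ replaces $\mathsf b$ by $k\mathsf b+D\mathsf b$.

Let $\mathsf E_1$ be the unipotent matrix function that takes $\mathcal T$ to $\mathcal R$. The rows $R_1,R_2,R_3$ of $\mathsf E_1T_+$ have the symbols (5.2) for $k\ge k_0$. By Lemma 5.3(1), $\sigma_1\ne0$. Put
$$R_2'=R_2-\frac{\sigma_2}{\sigma_1}R_1,\qquad R_3'=R_3-\frac{\sigma_3}{\sigma_1}DR_1 .$$
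The terms containing $\mathsf u_j$ cancel, and $D\mathsf m_j/\mathsf m_j$ is affine in $j$. So the symbols of $R_2'$ and $R_3'$ have the form
$$\mathsf m_j(p_2+jq_2)+O(k^{-1}),\qquad k\,\mathsf m_j(p_3+jq_3)+O(1).$$
The second minor in Lemma 5.3(1) shows that $q_2\ne0$. Hence
$$R_3''=R_3'-\frac{q_3}{q_2}DR_2'-\frac{p_3q_2-p_2q_3}{q_2\sigma_1}R_1$$
has a bounded symbol.

Let $\mathsf E_2$ be the lower triangular unipotent first-order operator that takes $(R_1,R_2,R_3)$ to $(R_1,R_2',R_3'')$. Consider
$$\mathsf M=\operatorname{diag}(D^{-1},1,1)\,\Pi_+\mathsf E_2\,\Pi_+\mathsf E_1\,\Pi_+(T_++T_-).$$
We claim that $\mathsf M$, as an operator into $W^0$, is close in norm to its value at $\mathbf d_0$. There are three points to check.

- The symbol of $\mathsf E_2\mathsf E_1T_+$, with its first row divided by $k$, is uniformly close to its value at $\mathbf d_0$. This follows from Lemma 5.2 and Cauchy's inequality.
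- The coefficients of $\mathsf E_1$ and $\mathsf E_2$ are close to constants. So the operators $\Pi_+\mathsf E_i(1-\Pi_+)$ are small from $W^{-3}$ to $W^3$.
- The terms of $T_-$ decay exponentially in $k$, and at $\mathbf d_0$ they contain only negative powers of $v$. So $\Pi_+T_-$ is small into $W^1$.

At $\mathbf d_0$, the operator $\mathsf M$ is a bounded Fourier multiplier. Its determinant is $k^{-1}\det(\mathsf t_{ij}(k))$ for $k\ge k_0$, and it is non-zero for the remaining $k$. By Lemma 5.3 this determinant is bounded away from zero. Hence $\mathsf M$ is invertible.

The operators $\Pi_+\mathsf E_i\Pi_+$ are unipotent, and so injective on positive series. This proves the assertion for the positive powers.

Finally, $\Pi_+T_0$ is small into $W^1$, and the constant term of $T_++T_-$ is a bounded functional. Eliminating the $\mathbf c_{jk}$ leaves a $2\times2$ system for $(\mathbf c_1,\mathbf c_3)$. It is close to the invertible one in Lemma 5.3(3). ∎

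## 6. Elimination of the counterterms

The function $\omega_0$ is a limit in $\mathcal O$ of real functions $\omega_1=(1-s)P(s)$ with $P$ a polynomial. Indeed, $\omega_0e^{-\epsilon S^2}\to\omega_0$ in $\mathcal O$. Moreover, $\omega_0e^{-\epsilon S^2}\cosh^2S$ is a continuous function of $\tanh S$ on a closed lens, holomorphic inside, so it is a uniform limit of polynomials.

We consider data
$$\mathbf d=(\mathcal G_h,\ \omega_1+\omega[\mathbf c],\ \eta/2,\ \eta/2),\qquad \mathbf c,\eta\ \text{real}.\tag{6.1}$$
Write $\Lambda(v)$ and $\Lambda_{\rm S}(v)$ for $\lambda(\mathbf d^v)$ in versions (C) and (S). Put $\mathsf J=\operatorname{diag}(1,-1,1)$.

**Lemma 6.1.** *Let $\mathcal A=\{R'\le|v|\le R''\}$, where $\frac14\le R'\le\frac12$ and $R\le R''\le2R$. Suppose that $\mathbf d$ is close to $\mathbf d_0$ on $\mathcal A$ in version (C), and on $\frac15\le|v|\le5$ in version (S). Then:*

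1. *$\Lambda_{\rm S}(v)=\Lambda(ve^{i\tau_{\rm S}(v)})$ for a small holomorphic function $\tau_{\rm S}$, wherever both sides are defined.*
2. *$\Lambda(\bar v)=\mathsf J\overline{\Lambda(v)}$ and $(T\bar{\mathbf c})(\bar v)=\mathsf J\overline{(T\mathbf c)(v)}$.*
3. *$\sup_{\mathcal A}|\Lambda|\le C\sup_{\mathcal A}|\Pi\Lambda|$.*

*Proof.* For the (S)-solution with data $\mathbf d^v$, the function $\Theta(x,0)$ has a simple critical point near $i\log3$. Call the critical value $\Theta_*+\tau_{\rm S}(v)$. Translate $x$ so that the critical point becomes $q_*$, and restrict to the contour. The result is a (C)-solution with data $\mathbf d^{ve^{i\tau_{\rm S}}}$. Uniqueness gives (1).

Assertion (2) follows from uniqueness and the symmetry $(x,X,S,U)\mapsto(-\bar x,-\bar X,\bar S,\bar U)$, which preserves the contour.

In version (S), the reflection $(x,X)\mapsto(-x,-X)$ gives $\Lambda_{\rm S}(1/v)=\mathsf J\Lambda_{\rm S}(v)$. So by (1), for each $v$ with $|v|=R'$ there is a $v'$ with $\frac32\le|v'|\le5$ and $\Lambda(v)=\mathsf J\Lambda(v')$.

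Let $\epsilon=\sup_{\mathcal A}|\Pi\Lambda|$. Write a component of $\Lambda-\Pi\Lambda$ as $c+f$, where $f$ is holomorphic on $|v|\ge R'$ and vanishes at infinity. Put $n=\sup|f|$. The Schwarz lemma gives $|f(v')|\le n/3$.

For the first and third components, $c=0$ and $n\le2\epsilon+n/3$. For the second, $|2c+f(v)|\le2\epsilon+n/3$ on $|v|=R'$. Averaging over this circle gives $2|c|\le2\epsilon+n/3$, and then $n\le4\epsilon+2n/3$. This proves (3). ∎

**Proposition 6.2.** *Fix a small $\eta>0$. If $\epsilon_*=\|\mathcal G_h-\mathcal G_0\|+\|\omega_1-\omega_0\|$ is small enough, there is a real control with $\|\mathbf c\|_R\le C\epsilon_*$ such that $\Lambda_{\rm S}\equiv0$ for the data (6.1).*

*Proof.* Let
$$R_n=R(1+2^{-n}),\qquad \mathcal A_n=\{(2+2^{1-n})^{-1}\le|v|\le R_n\}.$$
We construct real controls $\mathbf c^{(n)}$, starting from $\mathbf c^{(0)}=0$. Let $\Lambda_n$ be the corresponding counterterm, and put $\epsilon_n=\sup_{\mathcal A_n}|\Lambda_n|$.

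For the data $(\mathcal G_0,\omega_0,\eta/2,\eta/2)$, the (S)-solution at $v=e^{it}$ is (2.4) with amplitude $a+\eta\cos t$. So $\Lambda_{\rm S}=0$. Then $\Lambda=0$ on $\mathcal A_0$, by Lemma 6.1(1) and analytic continuation. Hence $\epsilon_0\le C\epsilon_*$.

Suppose that the $n$-th data are close to $\mathbf d_0$ as in Lemma 6.1, with $\mathcal A=\mathcal A_n$. Apply Proposition 5.4 on the circle of radius $r=(R_n+R_{n+1})/2$ to solve
$$\Pi(\Lambda_n+T\dot{\mathbf c})=0,$$
and put $\mathbf c^{(n+1)}=\mathbf c^{(n)}+\dot{\mathbf c}$. By Lemma 6.1(2) and uniqueness, $\dot{\mathbf c}$ is real.

Cauchy's inequality gives $\|\dot{\mathbf c}\|_r\le C4^n\epsilon_n$. So on $\mathcal A_{n+1}$ the change of the data, with the required $D$-derivatives, has norm at most $C2^{Nn}\epsilon_n$ for a fixed $N$. The same bound holds in version (S).

In (5.1), we have $d\lambda(\mathbf d')=iD\Lambda_n=O(2^n\epsilon_n)$ on $\mathcal A_{n+1}$, and $d\tau(\mathbf d')$ is small. Taylor's formula therefore gives
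$$\Lambda_{n+1}=\Lambda_n+T\dot{\mathbf c}+O(2^{N'n}\epsilon_n^2)\quad\text{on }\mathcal A_{n+1},\qquad N'=2N+1.$$
The projection $\Pi$ is uniformly bounded in the supremum norm on these annuli. By Lemma 6.1(3),
$$\epsilon_{n+1}\le C2^{N'n}\epsilon_n^2.$$
Thus $x_n=C2^{N'(n+1)}\epsilon_n$ satisfies $x_{n+1}\le x_n^2$.

If $\epsilon_*$ is small, the sum of all changes is $O(\epsilon_*)$. This keeps the data close to $\mathbf d_0$ and completes the induction. The controls converge, and $\epsilon_n\to0$. By Lemma 6.1(1), the limit satisfies $\Lambda_{\rm S}=0$ near $|v|=1$, and hence identically. ∎

## 7. Proofs of Theorems I and II

It suffices to prove Theorem II. Fix $\eta$, choose approximations $\omega_1\to\omega_0$ as $m\to\infty$, and apply Proposition 6.2 with $h=1/m$.

The function $\omega=\omega_1+\omega[\mathbf c]$ is real. It is a convergent series in $s,\psi,\psi^*$, which are analytic on $S^2$. So (2.2) defines a real analytic metric $g$, which does not depend on $t$.

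Let $(U,\Phi,\beta(t))$ be the (S)-solution for $\mathbf d^{e^{it}}$. It is holomorphic and periodic in $t$ near $\mathbf R$. For real $t$ it is real, by uniqueness. As $m\to\infty$, it tends to (2.4) with amplitude $a(t)<1$. So for real $t$, both $\Phi$ and $X\mapsto\Theta$ are diffeomorphisms. Define
$$u_t(\Theta+t,S)=U+\tfrac12U_X^2,\qquad \rho_t=\tfrac12+h^2(u_{\beta(t)}+u_t).$$
Since $\lambda=0$, we have $\mathcal D(\rho_t)=0$ for the metric $g$, away from the poles.

*Analyticity away from the poles.* Each curve $\Phi(\{y=\text{const}\})$ is analytic and non-characteristic. The Cauchy data of $U$ on it are analytic in $(t,x)$. Let $\tilde U(t,X,S)$ be the local Cauchy–Kowalevski solution with the same 2-jet along this curve. Then $\tilde U\circ\Phi-U$ satisfies the hypotheses of Fact 1.2(2), so it vanishes. Hence $\rho_t$ is jointly analytic there.

*Analyticity at the poles.* For large $|S|$ we have $\Phi=\operatorname{id}$. So $u_t$ is also defined for complex $t$ near $\mathbf R$, and is holomorphic in $t$. All its $(\Theta,S)$-derivatives are $O(e^{-|S|/2})=O(|\zeta|^{m/2})$ as $\zeta\to0$. So $\rho_t$ is $C^3$ at the pole when $m\ge8$, and $M$ is close to the identity there. Let $\Delta_t$ be the Laplacian in the complex $t$-plane. Then
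$$\mathcal D(\rho)-\Delta_t\rho=0$$
is an analytic elliptic system for the real and imaginary parts of $\rho$, in four real variables. Fact 1.2(1) shows that $\rho_t$ is jointly analytic. The other pole is symmetric.

Lemma 2.1 now gives the embeddings $f_t$. We have $\rho_t-\frac12=O(h)$, $|\nabla\rho_t|=O(h)$ and $M=O(1)$, which proves (1). The curvature $K$ tends uniformly to $K_0(S)$. So it is bounded, and it is negative only on a band of area $O(h)$. The Gauss–Bonnet theorem gives (2).

*The volume.* Put $r=\sqrt{2\rho}$. We have $\operatorname{Vol}=\frac13\int p\,dA$ and $\int pr^{-3}dA=4\pi$. Hence
$$\operatorname{Vol}f_t=\tfrac12\operatorname{Area}(g)-\tfrac{2\pi}3+\mathcal W(\rho_t),\qquad \mathcal W(\rho)=\int\Bigl(\frac p3+\frac p{6r^3}-\frac12\Bigr)dA.$$
With $\hat\rho=\rho-\frac12$ and $n=|\nabla\rho|^2$, the integrand is analytic in $(\hat\rho,n)$ and equals
$$\tfrac12\hat\rho^2-\tfrac14n+O(|\hat\rho|^3+|\hat\rho n|+|n|^2).\tag{7.1}$$

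For $\rho^\beta=\frac12+h^2u_\beta$, this integrand is
$$h^2\beta^2\bigl(\tfrac12\tanh^2hS-\tfrac14\operatorname{sech}^2hS\bigr)+O(h^3+h^2e^{-|S|}).$$
The first term has integral zero for the round metric with Mercator coordinates $(h\Theta,hS)$. The form $dA$ is $1+O(h)$ times the area form of that metric. Thus $\mathcal W(\rho^\beta)=O(h^3)$, uniformly for complex $\beta$ near $\beta_0$. Since $\beta(t)\to\beta_0$, Cauchy's inequality gives
$$\mathcal W(\rho^{\beta(t)})-\mathcal W(\rho^{\beta(0)})=o(h^3).$$

Next, the sphere consists of $m$ periods in $\Theta$, so (7.1) gives
$$\mathcal W(\rho_t)-\mathcal W(\rho^{\beta(t)})=-\frac{h^3}4\int_0^{2\pi}\!\!\int_{\mathbf R}\bigl(2u_{\beta(t)}'\,\partial_Su_t+|\partial u_t|^2\bigr)\,dS\,d\Theta+O(h^4).$$
We evaluate the limit of this integral with (2.4), using $d\Theta=(1-a(t)w\cos X)\,dX$. Let $G=(\beta_0\tilde S\tanh S+U_0)'$, so that $G'=1-K_0$. Up to a term independent of $t$, the limit is
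$$\pi a(t)^2\int(w^2+w'^2-2Gww')\,dS=2\pi a(t)^2\int(w^2+w'^2)\,dS.$$
Here we used
$$-2\int Gww'=\int(1-K_0)w^2=\int(w^2+w'^2).$$
This proves (3), with $c=\frac\pi2\int(w^2+w'^2)\,dS>0$. In particular $\operatorname{Vol}f_\pi>\operatorname{Vol}f_0$ for large $m$. Theorems I and II follow. ∎

## Appendix A. The multipliers at the model solution

We prove Lemma 5.3. At $\mathbf d_0$, the variation $\dot\omega=b(S)e^{ik\Theta}$ gives
$$\dot\chi_2=(k^2b-b'')e^{ik\Theta},\qquad \dot F=\Theta_X\dot\chi_2.$$
Up to non-zero constants, $\mathcal R_1,\mathcal R_2,\mathcal R_3$ are
$$\iint\dot Fw\cos x,\qquad \iint\dot Fw\sin x,\qquad \iint_B\dot\chi_2/\kappa.$$
Put $\varrho=aw(S)$, and recall that $\oint e^{ik(x-\varrho\sin x)}dx=2\pi J_k(k\varrho)$. Integrate by parts in $x$. For $k\ge1$ we find, up to non-zero constants independent of $k$, that $\mathcal R_i=\int(k^2b-b'')\,\varsigma_i\,dS$, where
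$$\varsigma_1=\frac{\varrho J_k'(k\varrho)}k,\qquad \varsigma_2=\frac{J_k(k\varrho)}k,\qquad \varsigma_3=\frac{J_k(k\varrho)}\kappa\,\mathbf 1_{|S|<y_0}.$$
For $k=0$, the densities of $\mathcal R_1$ and $\mathcal R_3$ are $w^2$ and $\mathbf 1_{|S|<y_0}/\kappa$.

*Proof of (2) and (3).* Suppose that a linear combination $\varsigma$ of the densities annihilates all $b=P(s)\operatorname{sech}^kS$. For $k=0$, use $b=P(s)\operatorname{sech}^2S$ instead. Polynomials are dense in $C^2[0,1]$, so $\varsigma''=k^2\varsigma$ in the sense of distributions. Since $\varsigma$ tends to zero at infinity, it vanishes.

The third density is unbounded at $y_0$, and the others are not. For $k\ge1$, the ratio $\varsigma_1/\varsigma_2$ is not constant. So the combination is trivial.

*Proof of (1).* By (2.5), only a neighborhood of $S=0$ matters. Debye's formula [O] states that
$$J_k(k\varrho)=\frac{e^{-k\vartheta(\varrho)}\bigl(1+O(1/k)\bigr)}{\sqrt{2\pi k}\,(1-\varrho^2)^{1/4}},\qquad \vartheta=\operatorname{arccosh}\frac1\varrho-\sqrt{1-\varrho^2},$$
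uniformly in a complex neighborhood of $\varrho=a$. It may therefore be differentiated. Note that $\Theta_*=i\vartheta(a)$.

Cut off near $S=0$ and move $k^2-\partial_S^2$ onto the densities. Up to exponentially small terms,
$$\mathsf t_{ij}(k)=k^{o_i}\int f_{ik}(s)\,(ks)^j\,k^{1/2}e^{-k\tilde\vartheta}dS,\qquad \tilde\vartheta=\vartheta(\varrho)-\vartheta(a)+\log\cosh S .$$
The function $\tilde\vartheta$ has a non-degenerate minimum $0$ at $S=0$. Near $s=0$, the $f_{ik}$ converge in $C^2$. Up to non-zero constants and a common non-vanishing factor, their limits are
$$f_1=\sqrt{1-\varrho^2},\qquad f_2=1,\qquad f_3=1/\kappa .$$

We use Andréief's identity
$$\det\Bigl(\int\phi_i\phi_j'\,d\mu\Bigr)=\frac1{l!}\int\det(\phi_i(s_n))\det(\phi_j'(s_n))\,d\mu^{\otimes l}$$
for two families $\phi_i,\phi_j'$ of $l$ functions. Both determinants on the right are divisible by the Vandermonde determinant of the $s_n$. Rescale $S$ by $k^{-1/2}$. The leading $l\times l$ minor is then asymptotic to a non-zero constant times
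$$\operatorname{Wr}(f_1,\dots,f_l)(0)\;k^{o_1+\dots+o_l-l(l-1)/2},$$
provided this Wronskian is non-zero. The exponent equals $1$ for $l=1,2,3$.

We compute the Wronskians in the variable $z=\tanh^2(S/\alpha)$, in which
$$f_1=\sqrt{1-a^2(1-z)^\alpha},\qquad f_3=(\gamma-1-\gamma z)^{-1/2}.$$
At $z=0$, the numbers $f_1$, $f_1'$ and $f_3'$ are positive, and
$$\frac{f_1''}{f_1'}=1-\alpha-\frac{f_1'}{f_1}<1<\frac32(1+\alpha)=\frac{f_3''}{f_3'}.$$
So all three Wronskians are non-zero. ∎
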